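\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]

\begin{document}

\title{Exact asymptotics of the invariant density and of slowdown\\ for ballistic RWRE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $P$ be a uniformly elliptic i.i.d.\ environment on $\Z^d$, $d\ge2$, satisfying condition $(T)$, and let $Q$ be the invariant measure of the environment viewed from the particle. We prove that the tail of $dQ/dP$, the tail of the regeneration times and the annealed probability of slowdown all have the form $\exp(-(I+o(1))(\log u)^d)$. The constant $I>0$ is the same in the three cases, and it is finite exactly when $P$ is nestling. We also find the quenched asymptotics of slowdown. Earlier upper bounds reached every exponent below $d$ for $d\ge3$, and exponents below $4/3$ for slowdown in $d=2$. Finally, using an estimate from a recent preprint on the ballisticity conjecture, we replace $(T)$ by directional transience.

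\noindent MSC 2020 \emph{subject classifications.} 60K37, 60F10, 82D30.
\end{abstract}

\section{Introduction}
\subsection{Background}
Let $d\ge2$ and $\mathcal E_d=\{\pm e_1,\dots,\pm e_d\}$. An environment $\omega$ attaches to each $x\in\Z^d$ a probability vector $\omega(x,\cdot)$ on $\mathcal E_d$. The random walk in random environment (RWRE) is the Markov chain $(X_n)$ that jumps from $x$ to $x+e$ with probability $\omega(x,e)$. Its quenched law, when it starts at $x$, is $P^x_\omega$. The environment has law $P$, and $\prob^x=P\otimes P^x_\omega$ is the annealed law. The corresponding expectations are $E^x_\omega$, $E$ and $\E^x$. Throughout the paper we assume:
\begin{itemize}
\item $P=\nu^{\Z^d}$ is i.i.d.;
\item $P$ is uniformly elliptic: for some $\kappa>0$, every $\pi\in\supp\nu$ has $\min_e\pi(e)\ge\kappa$.
\end{itemize}

\subsubsection{Ballisticity}
\begin{definition}[Sznitman \cite{Sz01}]\label{def:T}
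Condition $(T)$ holds in direction $\ell_0\in S^{d-1}$ if, for all $\ell$ in a neighborhood of $\ell_0$ and all $b>0$, the $\prob^0$-probability of reaching $\{x\cdot\ell\le-bL\}$ before $\{x\cdot\ell\ge L\}$ decays exponentially in $L$.
\end{definition}
Under $(T)$, $X_n/n$ converges a.s.\ to a deterministic velocity $v$ with $v\cdot\ell_0>0$ \cite{Sz01}. By \cite{BDR,GR}, sufficiently fast polynomial decay in Definition \ref{def:T} already implies $(T)$. The recent preprint \cite{OAI} obtains a nonzero velocity from transience in direction $\ell_0$ alone.

\subsubsection{Environment Viewed from the Particle}
Write $\sigma_x\omega=\omega(x+\cdot)$. The process $\sigma_{X_n}\omega$ is a Markov chain on environments. By a theorem of Kozlov \cite{Ko}, an invariant probability measure $Q\ll P$ for this chain is equivalent to $P$, and there is at most one such measure. Following work of Bolthausen and Sznitman \cite{BS}, the measure $Q$ was constructed under $(T)$ by Berger, Cohen and Rosenthal \cite{BCR} for $d\ge4$, and by Peretz \cite{Pe} for $d=2,3$.

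The law $P$ is \emph{nestling} if $0$ lies in the interior of the convex hull of the support of the local drift $\sum_e\omega(0,e)e$. Peretz showed that
\begin{equation}\label{eq:old}
ce^{-C(\log u)^d}\le P(dQ/dP>u)\le Ce^{-c(\log u)^\alpha}\qquad\text{for every }\alpha<d,
\end{equation}
the lower bound for nestling $P$ and the upper bound for $d\ge3$.

\subsubsection{Slowdown Estimates}
A time $n\ge1$ is a \emph{regeneration time} in direction $\ell$ if $X_k\cdot\ell<X_n\cdot\ell$ for all $k<n$ and $X_k\cdot\ell\ge X_n\cdot\ell$ for all $k>n$. We list these times as $\tau_1<\tau_2<\cdots$ and put $\tau_0=0$. Their tail controls the probability that the walk travels more slowly than $v$.

For nestling $P$, Sznitman \cite{Sz00} obtained $\prob^0(\tau_1>u)\ge ce^{-C(\log u)^d}$ from the na\"ive trap, a ball of radius of order $\log u$ in which all drifts point inward. Upper bounds $Ce^{-(\log u)^\alpha}$ were proved by Sznitman \cite{Sz01,Sz02} for $\alpha<2d/(d+1)$, by Berger \cite{Be} for $\alpha<d$ when $d\ge4$, and by Peretz \cite{Pe} for $\alpha<3$ when $d=3$. Berger conjectured that his bound holds for $d=2$ as well, and pointed out that his method fails there. To our knowledge this case has remained open, and the exponent $\alpha=d$ has not been reached in any dimension $d\ge2$.

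\subsection{Main results}
Let $G_\omega(x,z)$ be the expected number of visits to $z$ under $P^x_\omega$, and let $G=G_\omega(0,0)$. We regard $\log G$ as the depth of the trap at the origin. Our first result defines the constant that appears in all the others.

\begin{theorem}\label{thm:trap}
Let $d\ge2$ and assume $(T)$. The limit
\[
I=-\lim_{\lambda\to\infty}\lambda^{-d}\log P(G\ge e^\lambda)
\]
exists in $(0,\infty]$. It is finite if and only if $P$ is nestling.
\end{theorem}

The next theorem closes the gap in \eqref{eq:old} and covers $d=2$. Its proof also gives a new construction of $Q$.

\begin{theorem}\label{thm:density}
Let $d\ge2$ and assume $(T)$. The invariant probability measure $Q$ equivalent to $P$ exists, and
\[
\lim_{u\to\infty}\frac{\log P(dQ/dP>u)}{(\log u)^d}=-I.
\]
\end{theorem}

\begin{theorem}\label{thm:slow}
Let $d\ge2$ and assume $(T)$. Let $\ell\in S^{d-1}$ and $0<a<v\cdot\ell$, and take regeneration times in direction $\ell$. Then
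\begin{equation}\label{eq:annealed}
\lim_{u\to\infty}\frac{\log\prob^0(\tau_1>u)}{(\log u)^d}
=\lim_{n\to\infty}\frac{\log\prob^0(X_n\cdot\ell\le an)}{(\log n)^d}=-I.
\end{equation}
If $P$ is nestling, then for $P$-a.e.\ $\omega$
\begin{equation}\label{eq:quenched}
P^0_\omega(X_n\cdot\ell\le an)=\exp\Big(-n\exp\big(-(1+o(1))\,(d\log n/I)^{1/d}\big)\Big).
\end{equation}
\end{theorem}

Our last result weakens the hypothesis.

\begin{theorem}\label{thm:T}
Let $d\ge2$ and suppose that $X_n\cdot\ell_0\to\infty$ $\prob^0$-a.s. Then $(T)$ holds in direction $\ell_0$. Hence Theorems \ref{thm:trap}--\ref{thm:slow} hold for every directionally transient walk.
\end{theorem}

\begin{remark}
Theorem \ref{thm:T} is a short deduction from the central estimate of the preprint \cite{OAI}, quoted as Theorem \ref{thm:OAI} below, and from \cite{BDR,GR}. The substance of it belongs to those works. Theorems \ref{thm:trap}--\ref{thm:slow}, as stated under $(T)$, do not depend on \cite{OAI}. We do not obtain a closed formula for $I$.
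\end{remark}

\subsection{Remarks on the proofs and structure of the paper}
To prove $I>0$ we estimate the cost of steering the walk from one box to the next. The idea of steering along one of many routes, so as to miss the bad boxes, is Berger's \cite{Be}. His scheme loses a small power in the exponent. We avoid the loss with Lemma \ref{lem:recursion}, which averages over disjoint routes and improves the exponential moment of the cost by a fixed factor at each scale. This leaves enough room to make the costs of all scales geometrically summable. The only input about quenched fluctuations is the subdiffusivity of the quenched mean \cite{RS} (see also \cite{BZ}), which holds for all $d\ge2$.

To prove that the limit exists, we enlarge a trap. We cut it into tiles on which its limiting profile is nearly affine, and we repeat the tiles. This strategy is due to Basu, Ganguly and Sly \cite{BGS} in first passage percolation, where the gaps between tiles can be filled with large weights. No such monotonicity is available here. We glue supersolutions instead, using standard tools from the theory of viscosity solutions \cite{CIL}, and we have to remove the local minima that the gluing creates.

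Section \ref{sec:prelim} collects the inputs. Sections \ref{sec:cost} and \ref{sec:local} show that traps are localized, and Section \ref{sec:limit} proves Theorem \ref{thm:trap}. Theorems \ref{thm:slow} and \ref{thm:density} are proved in Sections \ref{sec:slow} and \ref{sec:density}. The appendix contains the proofs of a Gaussian approximation and of Theorem \ref{thm:T}.

Unnumbered constants $c,C>0$ may change from line to line. Condition $(T)$ is assumed everywhere except in Appendix \ref{sec:T}.

\section{Preliminaries}\label{sec:prelim}
We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the supremum norm, and $B(x,r)=\{z\in\Z^d:\|z-x\|\le r\}$. We consider only environments with values in $\supp\nu$. After a signed permutation of the axes, $v_1=\|v\|>0$. We call $x_1$ the \emph{level} of $x$, put $H_m=\{x:x_1=m\}$, and let $T_m$ be the hitting time of $H_m$. The \emph{lateral coordinate} of $x$ is
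\[
y(x)=(x_j-x_1v_j/v_1)_{j=2}^d\in\R^{d-1}.
\]
Thus $y(v)=0$, and $\|y(e)\|\le1$ for $e\in\mathcal E_d$.

Events indexed by $N$ hold \emph{with overwhelming probability} (w.o.p.) if their complements have probability at most $Ce^{-N^c}$. When the constants are uniform, this property survives polynomially many intersections.

The $j$th \emph{piece} of the walk is the path $(X_{\tau_j+n}-X_{\tau_j})_{0\le n\le\tau_{j+1}-\tau_j}$, for $j\ge0$. Its \emph{radius} is its maximal distance from $0$.

\begin{theorem}[\cite{SZ,Sz01}]\label{thm:regen}
\begin{enumerate}
\item If the walk is a.s.\ transient in direction $\ell$, then the event $\{X_n\cdot\ell\ge0\ \forall n\}$ has positive $\prob^0$-probability and all $\tau_j$ are finite. The pieces are independent, and those with $j\ge1$ have the law of piece $0$ conditioned on this event.
\item Assume $(T)$ and $v\cdot\ell>0$. Then the radius of piece $0$ has an exponential tail, $\tau_1$ has all moments, and $v=\E^0[X_{\tau_2}-X_{\tau_1}]/\E^0[\tau_2-\tau_1]$.
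\end{enumerate}
\end{theorem}

Regeneration times refer to the direction $e_1$, except in Section \ref{sec:slow}. The increments $y(X_{\tau_{j+1}}-X_{\tau_j})$, $j\ge1$, are centered. Put
\[
\Sigma=\frac{\operatorname{Cov}\big(y(X_{\tau_2}-X_{\tau_1})\big)}{\E^0[(X_{\tau_2}-X_{\tau_1})\cdot e_1]}.
\]
This matrix is nondegenerate, because $X_{\tau_2}-X_{\tau_1}$ takes each of the values $e_1$ and $e_1+e_j$, $j\ge2$, with positive probability. Let $Z_s$ be a centered Gaussian vector with covariance $s\Sigma$. We denote its density by $\varphi_s$ and its expectation by $\mathbf E$.

The level of $X_{\tau_j}$ is at least $j$. So Theorem \ref{thm:regen} and Bernstein's inequality give, for $t,N\ge1$,
\begin{gather}
\prob^0\big(X\text{ visits }\{x:x_1\le0,\ \|x\|\ge t\}\big)\le Ce^{-ct},\label{eq:back}\\
\prob^0\Big(\max_{n\le T_N}|y(X_n)|>t\sqrt N\Big)\le Ce^{-ct}.\label{eq:lateral}
\end{gather}

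The next result is proved in \cite{RS} for walks whose regeneration time has a moment of order greater than $176d$. It therefore holds under $(T)$.

\begin{theorem}[Rassoul-Agha, Sepp\"al\"ainen; see the end of Section 2 in \cite{RS}]\label{thm:RS}
For some $\alpha<1/2$, we have $E\big[|E^0_\omega X_n-\E^0X_n|^2\big]\le Cn^{2\alpha}$.
\end{theorem}

In Appendix \ref{sec:clt} we derive from it a Gaussian approximation that fails only with stretched exponentially small probability.

\begin{proposition}\label{prop:clt}
There are $\delta,C>0$ such that the following holds. Let $0\le m\le N$, and let $\phi:\R^{d-1}\to\R$ and its partial derivatives of order at most three be bounded by $1$. Then
\[
P\Big(\big|E^0_\omega\phi\big(y(X_{T_m})/\sqrt N\big)-\mathbf E\phi(Z_{m/N})\big|>N^{-\delta}\Big)\le Ce^{-N^\delta}.
\]
\end{proposition}

\section{Crossing costs}\label{sec:cost}
For an integer $w\ge1$ and an index $\cc=(t,a)\in\Z\times\Z^{d-1}$, define a \emph{cell} and its neighborhood by
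\[
C_w(\cc)=\{x\in\Z^d:\lfloor x_1/w^2\rfloor=t,\ \lfloor y(x)/w\rfloor=a\},\qquad
U_w(\cc)=\bigcup_{\|\cc'-\cc\|\le R}C_w(\cc').
\]
The integer $R\ge2$ is fixed in Lemma \ref{lem:steer}. We call $t$ the \emph{layer} and $a$ the \emph{lateral index}. A step of the walk changes each coordinate of the index by at most one. Each $Kw$-cell is a union of $K^{d+1}$ $w$-cells.

The \emph{successors} of $(t,a)$ are the indices $(t+2,a')$ with $\|a'-a\|\le1$. The \emph{cost} of a cell is
\[
Y_w(\cc)=\max_{\cc'\text{ successor of }\cc}\ \max_{x\in C_w(\cc)}\ -\log P^x_\omega\big(X\text{ hits }C_w(\cc')\text{ before leaving }U_w(\cc)\big).
\]
It depends only on the environment in $U_w(\cc)$, and $Y_w(\cc)\le Cw^2$ by ellipticity.

A \emph{route} is a sequence of cells, each a successor of the previous one. Its cost is the sum of the costs of all its cells but the last. By the strong Markov property, from any point of the first cell the walk reaches the last cell, without leaving the union of the neighborhoods, with probability at least $e^{-\text{cost}}$.

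\begin{lemma}\label{lem:steer}
There are $R$ and $C_0,\delta_0>0$ such that $P(Y_w(\cc)>C_0)\le Ce^{-w^{\delta_0}}$ for all $w$ and $\cc$.
\end{lemma}
\begin{proof}
Fix $x\in C_w(t,a)$ and a successor $\cc'$, and let $T=T_{(t+2)w^2}$. The level $(t+2)w^2$ lies between $w^2$ and $2w^2$ above that of $x$. Apply Proposition \ref{prop:clt} with $N=4w^2$ to a bump function supported in the lateral window of $\cc'$. Since $\Sigma$ is nondegenerate, there is $c_1\in(0,1)$ such that w.o.p.
\[
P^x_\omega(X_T\in C_w(\cc'))\ge c_1.
\]
Applying the proposition to a cutoff function, we find $R$ such that for each $z$ with $(t-1)w^2\le z_1\le(t+2)w^2$, w.o.p.
\[
P^z_\omega\big(\|y(X_T)-y(z)\|\ge Rw/2\big)\le c_1/8.
\]
By \eqref{eq:back} and Markov's inequality, w.o.p.\ the walk from $x$ goes below level $(t-1)w^2$ with quenched probability at most $c_1/4$. Intersect these events over all $x$ and $\cc'$, and over all $z$ in or adjacent to $U_w(\cc)$.

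Suppose the walk leaves $U_w(\cc)$ before time $T$ and before going below level $(t-1)w^2$. It does so at a site $z$ with $\|y(z)-y(x)\|\ge Rw$. From there it has probability at least $1/2$ of ending with $\|y(X_T)-y(x)\|\ge Rw/2$. Such an exit therefore has probability at most $c_1/4$, and $Y_w(\cc)\le C_0:=\log(2/c_1)$.
\end{proof}

Write $Y^+_w=(Y_w-C_0)^+$. The following inequality is deterministic.

\begin{lemma}\label{lem:recursion}
Let $m\ge1$ be an integer. For every sufficiently large integer $K$, and all $w$ and $\cc$,
\begin{equation}\label{eq:recursion}
Y_{Kw}(\cc)\le 2K^2C_0+\frac1m\sum_{\cc':\,C_w(\cc')\subset U_{Kw}(\cc)}Y^+_w(\cc').
\end{equation}
\end{lemma}
\begin{proof}
Shifting the labels, we may assume $\cc=0$. All indices below refer to $w$-cells. The starting point $x$ lies in a cell $(t_0,a_0)\in[0,K^2)\times[0,K)^{d-1}$. The target is a successor of $\cc$ at scale $Kw$. It consists of the cells with $2K^2\le t<3K^2$ and with $a$ in a cube of side $K$ contained in $[-K,2K)^{d-1}$. Let $a^*$ be a central point of this cube. Put $M=2m^2$, and let $\mathcal W$ be the set of cells whose index is within distance $M$ of $(t_0,a_0)$.

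Let $e$ be a coordinate vector of $\Z^{d-1}$. For $|t-t_0|\le M$ define
\[
\gamma^0(t)=0,\qquad\gamma^1(t)=\lfloor(t-t_0)/2\rfloor e.
\]
Extend both to $t>t_0+M$, with $\|\gamma^i(t+2)-\gamma^i(t)\|\le1$, by moving each coordinate monotonically until $\gamma^i=a^*-a_0$. For large $K$ this value is reached before layer $2K^2$.

From a cell $(t',a')\in\mathcal W$, the \emph{$i$-route} visits the cells
\[
\big(t,\ a'-\gamma^i(t')+\gamma^i(t)\big),\qquad t=t',t'+2,\dots,
\]
and stops as soon as $t\ge2K^2$. Its \emph{offset} $a'-\gamma^i(t')$ is within $2M$ of $a_0$. For large $K$, therefore, the route has at most $2K^2$ steps, it ends in the target, and the neighborhoods of its cells lie in $U_{Kw}(\cc)$. Two $i$-routes with different offsets have no cell in common.

Consider any nearest-neighbor path from $x$, up to its exit from $\mathcal W$. We claim that for $i=0$ or for $i=1$ it visits cells with at least $m$ different offsets. If the lateral index $a$ takes at least $m$ values, use $i=0$. Otherwise $a$ stays within $m$ of $a_0$, so $t$ takes more than $M$ consecutive values. Then $\gamma^1(t)$ takes at least $m^2$ values, and so $a-\gamma^1(t)$ takes at least $m$ values. This proves the claim.

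Let $y^*$ be the right side of \eqref{eq:recursion}. Call a cell of $\mathcal W$ \emph{open} if its $0$-route or its $1$-route costs at most $y^*$. Among $m$ disjoint routes, at least one costs at most $y^*$. By the claim, the walk a.s.\ visits an open cell before it leaves $\mathcal W$. The strong Markov property at the first such visit gives \eqref{eq:recursion}.
\end{proof}

Put $D=(2R+1)^d$.

\begin{proposition}\label{prop:moment}
There are integers $K\ge2^{d+1}$ and $w_0$, and a number $\vartheta_0>0$, with the following property. Let $w_j=w_0K^j$ and $\vartheta_j=\vartheta_02^{dj}$. Then for all $j\ge0$ and every finite set $\mathcal C$ of indices,
\begin{equation}\label{eq:moment}
E\exp\Big(\frac{\vartheta_j}{D}\sum_{\cc\in\mathcal C}Y^+_{w_j}(\cc)\Big)\le2^{|\mathcal C|}.
\end{equation}
\end{proposition}
\begin{proof}
Distinct indices that are congruent modulo $2R+1$ have independent costs. By H\"older's inequality over the $D$ congruence classes, \eqref{eq:moment} follows from
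\begin{equation}\label{eq:single}
E\exp\big(\vartheta_jY^+_{w_j}(\cc)\big)\le2\qquad\text{for all }\cc.
\end{equation}
Let $m=2^{d+1}D$. Take $K\ge2^{d+1}$ such that Lemma \ref{lem:recursion} holds and $K^{\delta_0}\ge2^d$. We choose $w_0$ below. Given $w_0$, we take $\vartheta_0\le1$ so small that \eqref{eq:single} holds for $j=0$. This is possible because $Y_{w_0}\le Cw_0^2$.

Assume \eqref{eq:single} for $j$, and write $Y^+=Y^+_{w_{j+1}}(\cc)$. Since $2\vartheta_{j+1}/m=\vartheta_j/D$, the bounds \eqref{eq:recursion} and \eqref{eq:moment} give
\[
Ee^{2\vartheta_{j+1}Y^+}\le\exp\big(4K^2C_0\vartheta_{j+1}\big)\,2^{DK^{d+1}}\le\exp\big(C_K2^{d(j+1)}\big),
\]
where $C_K$ does not depend on $w_0$ or $j$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:steer},
\[
Ee^{\vartheta_{j+1}Y^+}\le1+\big(P(Y^+>0)\,Ee^{2\vartheta_{j+1}Y^+}\big)^{1/2}
\le1+C\exp\Big(\tfrac12\big(C_K-w_0^{\delta_0}\big)2^{d(j+1)}\Big).
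\]
For large $w_0$ this is at most $2$ for every $j$.
\end{proof}

\section{Localization of traps}\label{sec:local}
Let $h(x)=P^x_\omega(X_n\ne0\ \forall n\ge0)$. This function is harmonic for the walk off the origin, $h(0)=0$, and $1/G=\sum_e\omega(0,e)h(e)$. Moreover,
\begin{equation}\label{eq:connected}
\text{for }0<t\le1\text{, the set }\{h<t\}\text{ is connected and contains }0.
\end{equation}
Indeed, start the walk in a component of this set that does not contain $0$. If the walk leaves the component, it does so at a site where $h\ge t$. If it never leaves, then $h(X_n)\to1$ by L\'evy's zero--one law. Optional stopping gives $h\ge t$ at the starting point, a contradiction.

\begin{proposition}\label{prop:local}
For all $\eps,M>0$ there is $L$ such that, for all large $\lambda$,
\[
P\big(h\ge e^{-\eps\lambda}\text{ outside }B(0,L\lambda)\big)\ge1-e^{-M\lambda^d}.
\]
\end{proposition}
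\begin{proof}
Fix $J_0$ with $2^{J_0}\ge R+1$. Let $n=2^{J+J_0}$ be large, and put $n_j=n2^{-j}$.

\emph{Step 1: a family of escape routes.}
Fix $x\in B(0,n^2)\setminus\{0\}$. Let $y_*(x)$ be the first coordinate of $y(x)$, and choose $\varsigma\in\{\pm1\}$ with $\varsigma y_*(x)\ge0$. For each $z\in\{n,\dots,2n-1\}^{d-1}$ we describe a way for the walk to escape from $x$.

First the walk makes at most $Cn$ prescribed lateral steps, to the $w_0$-cell in the layer of $x$ with lateral index $\lfloor y(x)/w_0\rfloor+\varsigma z$. It starts with the steps in direction $\varsigma e_2$, and so it avoids the origin. Then it performs stages $j=0,\dots,J-1$. Stage $j$ is a route of $Kn_j$ steps through $w_j$-cells, whose lateral index after $i$ steps is
\begin{equation}\label{eq:fan}
\lfloor y(x)/w_j\rfloor+\varsigma\Big\lfloor(1-s)\lfloor z/2^j\rfloor+sK\lfloor z/2^{j+1}\rfloor\Big\rfloor,\qquad s=\frac{i}{Kn_j}.
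\end{equation}
The vector multiplying $\varsigma$ has all its coordinates in $[n_j,Kn_j)$, and they change by at most one per step. The last cell of stage $j$ lies in a $w_{j+1}$-cell with lateral index $\lfloor y(x)/w_{j+1}\rfloor+\varsigma\lfloor z/2^{j+1}\rfloor$, and stage $j+1$ starts from that cell. The layers that are used do not depend on $z$.

Since $n_j\ge R+1$, the neighborhoods of all these cells lie in $\{\varsigma y_*>0\}$. In particular they avoid the origin. The last stage ends at a level at least $x_1+w_{J-1}^2$. This exceeds $n^{d+1}$ for large $n$, because $K\ge2^{d+1}$. Let $\Omega_n$ be the event that $h\ge1/2$ at all sites of level at least $n^{d+1}$. By \eqref{eq:back}, Markov's inequality and a union bound, $P(\Omega_n^c)\le Ce^{-cn^{d+1}}$.

Let $\mathcal C_j(x)$ be the set of cells from which stage $j$ makes a step, for some $z$. Then $|\mathcal C_j(x)|\le(Kn)^d$. Put
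\[
\Xi_j(x)=\vartheta_j\sum_{\cc\in\mathcal C_j(x)}Y^+_{w_j}(\cc).
\]
Each coordinate of the vector multiplying $\varsigma$ in \eqref{eq:fan} is nondecreasing in the corresponding coordinate of $z$, and it increases strictly when that coordinate increases by $2^{j+1}$. So each cell of $\mathcal C_j(x)$ is used by a fraction at most $(2/n_j)^{d-1}$ of the vectors $z$. Every $z$ gives an upper bound on $-\log h(x)$, and we average these bounds. Since $\sum_jn_j\le2n$ and $n_j^{d-1}\vartheta_j=\vartheta_0n^{d-1}2^j$, we obtain on $\Omega_n$
\begin{equation}\label{eq:average}
-\log h(x)\le Cn+Cn^{1-d}\sum_{j<J}2^{-j}\,\Xi_j(x).
\end{equation}

\emph{Step 2: a good point on every long path.}
By \eqref{eq:moment}, $Ee^{\Xi_j(x)/D}\le e^{K^dn^d}$. Jensen's inequality with the weights $2^{i-1-j}$, $j\ge i$, and Markov's inequality now give
\begin{equation}\label{eq:stages}
P\Big(\sum_{i\le j<J}2^{-j}\,\Xi_j(x)>2^{1-i}D(K^d+s)n^d\Big)\le e^{-sn^d},\qquad s>0.
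\end{equation}
Fix an integer $M'$, and then $J_1$ with $2^{1-J_1}D(K^d+M')\le1$. By \eqref{eq:stages}, outside an event of probability $|B(0,n^2)|e^{-M'n^d}$, the stages $j\ge J_1$ contribute at most $n^d$ to the sum in \eqref{eq:average} for every $x$.

Call $x$ \emph{bad} if the stages $j<J_1$ contribute more than $2D(K^d+1)n^d$. By \eqref{eq:stages} this has probability at most $e^{-n^d}$. It depends only on the environment in $B(x,An)$, where $A=A(J_1)$. So, outside an event of probability $|B(0,n^2)|^{M'}e^{-M'n^d}$, there are no $M'$ bad points for which these boxes are disjoint.

A path from $0$ to the complement of $B(0,3AM'n)$ contains $M'$ nonzero points of that box for which the boxes $B(x,An)$ are disjoint. Hence, for large $n$, with probability at least $1-e^{-(M'-1)n^d}$ every such path contains a point with $h\ge e^{-C_1n}$. The constant $C_1$ \emph{does not depend on $M'$}. By \eqref{eq:connected}, on this event
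\[
\{h<e^{-C_1n}\}\subset B(0,3AM'n).
\]
To finish, let $n$ be the largest power of two with $C_1n\le\eps\lambda$, and take $M'\ge1+M(2C_1/\eps)^d$.
\end{proof}

We record two consequences. On the event in Proposition \ref{prop:local}, the walk can go straight along $e_1$ out of the box and then escape. Thus $G\le\kappa^{-L\lambda-1}e^{\eps\lambda}$ on that event, and so
\begin{equation}\label{eq:I}
I:=\liminf_{\lambda\to\infty}\ -\lambda^{-d}\log P(G\ge e^\lambda)>0.
\end{equation}
Also, let $G_r$ be the expected number of visits to $0$, under $P^0_\omega$, before the exit from $B(0,r)$. On the same event $1/G\ge e^{-\eps\lambda}/G_{L\lambda}$. Therefore, for large $\lambda$,
\begin{equation}\label{eq:killed}
P\big(G>e^{\eps\lambda}G_{L\lambda}\big)\le e^{-M\lambda^d}.
\end{equation}

\section{Existence of the limit}\label{sec:limit}
In this section $I$ is the lower limit in \eqref{eq:I}. The main statement is the following.

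\begin{proposition}\label{prop:limit}
If $P$ is nestling, then $I<\infty$ and $\limsup_{\lambda\to\infty}-\lambda^{-d}\log P(G\ge e^\lambda)\le I$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:trap} assuming Proposition \ref{prop:limit}]
It remains to show that $I=\infty$ when $P$ is not nestling. In that case there is a unit vector $\ell$ on which every local drift has a nonnegative projection. Until the walk leaves $B(0,r)$, each step increases $(X_n\cdot\ell+dr)^2$ by at least $2\kappa$ in conditional expectation. Hence $G_r\le Cr^2$ for $r\ge1$. Now \eqref{eq:killed}, with $\eps=1/2$ and $M$ arbitrary, gives $I=\infty$.
\end{proof}

For the rest of the section $P$ is nestling.

\subsection{Supersolutions}
We say that a function $V$ is a \emph{supersolution} at $x$ if
\[
\sum_e\omega(x,e)\,e^{V(x+e)-V(x)}\le1.
\]
In that case so is $\theta V+c$ for $0\le\theta\le1$, by Jensen's inequality. So is any $V'\le V$ with $V'(x)=V(x)$.

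\begin{lemma}\label{lem:depth}
Let $r_1<r_2$. Suppose that with probability at least $p$ there is a function $V$ which is a supersolution on $B(0,r_2)\setminus B(0,r_1)$ and satisfies $V\ge\lambda+\max_{B(0,r_1+1)}V$ outside $B(0,r_2)$. Then
\[
P\big(G\ge e^\lambda/|B(0,r_1)|\big)\ge p/|B(0,r_1)|.
\]
\end{lemma}
\begin{proof}
By optional stopping for $e^{V(X_n)}$, a walk started in $B(0,r_1+1)$ leaves $B(0,r_2)$ before hitting $B(0,r_1)$ with probability at most $e^{-\lambda}$. Hence $\sum_{z\in B(0,r_1)}G_\omega(0,z)\ge e^\lambda$. Now use $G_\omega(0,z)\le G_\omega(z,z)$, a union bound and translation invariance.
\end{proof}

The set of slopes that a homogeneous environment can support is
\[
\mathcal S=\Big\{q\in\R^d:\ \sum_e\pi(e)e^{q\cdot e}\le1\text{ for some }\pi\in\supp\nu\Big\}.
\]
It is compact and star-shaped about $0$.

\begin{lemma}\label{lem:beta}
Let $\theta\in(0,1)$. There is $\beta\in(0,1)$ such that every $q$ in $\mathcal S'=\{q:\dist(q,\theta\mathcal S)\le\beta\}$ satisfies
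\[
\nu\Big(\pi:\ \sum_e\pi(e)e^{q\cdot e}\le1-\beta|q|\Big)\ge\beta.
\]
\end{lemma}
\begin{proof}
By the nestling property and compactness of the sphere, there is $c\in(0,1)$ such that $\nu(\pi:\sum_e\pi(e)\,e\cdot u\le-c)\ge c$ for all unit vectors $u$. Taylor's formula then gives the claim for $|q|\le c/2$.

Let $q_0\in\theta\mathcal S$ with $|q_0|\ge c/4$, and let $\pi_0$ witness that $q_0/\theta\in\mathcal S$. The function $t\mapsto\sum_e\pi_0(e)e^{tq_0\cdot e}$ is strictly convex, equals $1$ at $t=0$, and is at most $1$ at $t=1/\theta$. So it is less than $1$ at $t=1$. This strict inequality persists in a neighborhood of $(\pi_0,q_0)$. Finitely many such neighborhoods cover all these $q_0$, and the claim follows for small $\beta$.
\end{proof}

Fix $\theta$ and $\beta$ as in the lemma. A deterministic function $W$ is \emph{admissible} at $x$ if, for some $q\in\mathcal S'$,
\[
W(x+e)-W(x)\le q\cdot e+\beta|q|\qquad\text{for all }e\in\mathcal E_d.
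\]
Since $(1-t)e^t\le1$, such a $W$ is a supersolution at $x$ with probability at least $\beta$.

For example, $W(x)=\beta|x|$ is admissible wherever $|x|\ge1/\beta$. Lemma \ref{lem:depth} then gives $P(G\ge ce^{\beta N})\ge c\beta^{CN^d}$. This is Sznitman's na\"ive trap, and it shows that $I<\infty$.

The \emph{boundary} of a lattice cube consists of its sites that have a neighbor outside it. The other sites form its \emph{interior}.

\begin{lemma}[Gluing]\label{lem:glue}
Let $W^-\le W$ be deterministic functions on $\Z^d$, with $W$ admissible on a finite set $\mathcal D$. Let $\Delta_i\subset\mathcal D$ be disjoint lattice cubes, with subsets $\Delta_i'\subset\Delta_i$. Suppose that with probability at least $p_i$ there is a function $V_i\ge W^-$ on $\Delta_i$ such that
\begin{itemize}
\item $V_i$ is a supersolution in the interior of $\Delta_i$;
\item $V_i\ge W$ on the boundary of $\Delta_i$, and $V_i<W$ on $\Delta_i'$.
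\end{itemize}
Let $\mathcal Z=\mathcal D\setminus\bigcup_i\Delta_i'$. Then with probability at least $(\beta/2)^{|\mathcal Z|}\prod_ip_i$ there is a supersolution $V$ on $\mathcal D$ with $W^-\le V\le W$.
\end{lemma}
\begin{proof}
For $S\subset\mathcal Z$, let $A_S$ be the event that some $V$ with $W^-\le V\le W$ equals $W$ on $S$ and is a supersolution on $\mathcal D\setminus S$. This event is closed, and it depends only on the environment in $\mathcal D\setminus S$.

By independence, all the $V_i$ exist with probability at least $\prod_ip_i$. In that case let $V=\min(W,V_i)$ on $\Delta_i$ and $V=W$ elsewhere. A site with $V<W$ lies in the interior of some $\Delta_i$ and has $V=V_i$, so $V$ is a supersolution there. Thus $A_S$ occurs for $S=\mathcal D\cap\{V=W\}$, which is a subset of $\mathcal Z$.

Consequently some deterministic $S$ has $P(A_S)\ge2^{-|\mathcal Z|}\prod_ip_i$. Independently of $A_S$, the function $W$ is a supersolution on $S$ with probability at least $\beta^{|\mathcal Z|}$. When both events occur, the function $V$ given by $A_S$ is a supersolution on all of $\mathcal D$.
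\end{proof}

We recall some facts from \cite{CIL}. For $F:\R^d\to\R$, the set $\partial^-F(\xi)$ consists of all $q$ with $F(\xi+u)\ge F(\xi)+q\cdot u+o(|u|)$. Equivalently, $q=\nabla\phi(\xi)$ for a $C^1$ function $\phi$ such that $F-\phi$ has a strict local minimum at $\xi$. If $F$ is $A$-Lipschitz and $s>0$, its inf-convolution
\[
F^s(\xi)=\min_z\big\{F(z)+|\xi-z|^2/(2s)\big\}
\]
is $A$-Lipschitz and satisfies $F-A^2s\le F^s\le F$. For a minimizer $z$ and $q=(\xi-z)/s$, we have
\begin{equation}\label{eq:infconv}
|\xi-z|\le2As,\qquad q\in\partial^-F(z),\qquad F^s(\xi+u)\le F^s(\xi)+q\cdot u+|u|^2/(2s).
\end{equation}

\subsection{Enlarging a trap}
\begin{proof}[Proof of Proposition \ref{prop:limit}]
We have seen that $I<\infty$. Fix a small $\eps>0$, let $\theta=1-\eps$, and take $\beta$ from Lemma \ref{lem:beta}. In this proof $C$ depends only on $d$ and $\kappa$.

\emph{Step 1: the profile of a trap.}
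Choose $\lambda_k\to\infty$ along which the lower limit \eqref{eq:I} is attained. Apply Proposition \ref{prop:local} with $M=I+1$, and enlarge $L$ to an integer. For $\lambda=\lambda_k$, the event
\[
A_k=\big\{G\ge e^\lambda,\ h\ge e^{-\eps\lambda}\text{ outside }B(0,(L-1)\lambda)\big\}
\]
then has probability $\exp(-(I+o(1))\lambda^d)$. On $A_k$ put
\[
V=\lambda+\min\{\log(h+e^{-\lambda}),\,-\eps\lambda\}.
\]
This is a supersolution off the origin. It satisfies $0=V(0)\le V\le\theta\lambda$, and it equals $\theta\lambda$ outside $B(0,(L-1)\lambda)$. Its increments are at most $\log(1+1/\kappa)$. Away from the origin this follows from ellipticity, and at the origin from $\kappa h(e)\le1/G$. By \eqref{eq:connected}, every $x$ is joined to $0$ by a lattice path on which $V\le V(x)+1$.

Let $F_\omega$ be the multilinear interpolation of $x/\lambda\mapsto V(x)/\lambda$. These functions lie in a fixed set that is compact for the uniform norm. Hence there is a function $F$ such that
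\begin{equation}\label{eq:profile}
\limsup_{k\to\infty}\lambda_k^{-d}\log P\big(A_k,\ \sup|F_\omega-F|\le t\big)\ge-I\qquad\text{for all }t>0.
\end{equation}
Otherwise finitely many balls, each with a smaller exponent, would cover the compact set. In particular, $F$ is a uniform limit of functions $F_\omega$ along a subsequence of the $\lambda_k$. So $F$ is $C$-Lipschitz, $F\ge F(0)=0$, and $F=\theta$ outside $(-L,L)^d$. It has two further properties.
\begin{enumerate}
\item[(F1)] $\partial^-F(\xi)\subset\mathcal S$ for $\xi\ne0$.
\item[(F2)] For every $\xi$ and $t>0$, some polygonal path from $0$ to $\xi$ satisfies $F\le F(\xi)+t$.
\end{enumerate}
Property (F2) is inherited from $V$. For (F1), let $F-\phi$ have a strict local minimum at $\xi$. Along the subsequence, $V-\lambda\phi(\cdot/\lambda)$ has a local minimum at a site $x$ with $x/\lambda\to\xi$. At that site $\sum_e\omega(x,e)e^{\nabla\phi(\xi)\cdot e+o(1)}\le1$. Now use the compactness of $\supp\nu$.

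\emph{Step 2: tiles.}
Choose $\zeta>0$ with $\zeta L^d\log(2/\beta)\le\eps$. Then choose $\rho\in(0,\eps)$ with $(8\rho)^d\le\zeta/2$, and $\eta\in(0,\eps)$ such that $\eta/\zeta$ is a sufficiently small multiple of $\beta$.

By the theorems of Rademacher and Egorov, and by (F1), there is $r\le\rho$ with $1/r\in\mathbb N$ for which the following holds. Some family of closed cubes $\Delta_i$ of the grid $r\Z^d$, contained in $[-L,L]^d\setminus[-3\rho,3\rho]^d$, covers $[-L,L]^d$ up to volume $\zeta$. For each $i$ there is an affine function $F_i$, with gradient $q_i$, such that
\[
|F-F_i|\le\eta r\text{ on }\Delta_i,\qquad\dist(q_i,\mathcal S)\le\eta.
\]
After a small perturbation we may assume that no coordinate of any $q_i$ vanishes.

Let $p(n,q,t)$ be the probability that the cube $\{1,\dots,n\}^d$ carries a function that is a supersolution in the interior and is within $t$ of $x\mapsto q\cdot x$. Any translate of the cube, with any affine function of gradient $q$, gives the same probability.

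Put $n=\lfloor r\lambda\rfloor$. The sets $\lambda\Delta_i$ contain disjoint lattice cubes of side $n$. If $\sup|F_\omega-F|\le\eta r$, then on the $i$th of these cubes $V$ is within $3\eta n$ of $\lambda F_i(\cdot/\lambda)$. By \eqref{eq:profile} and independence, there are arbitrarily large $\lambda$ with
\begin{equation}\label{eq:tiles}
\prod_ip(n,q_i,3\eta n)\ge e^{-(I+\eps)\lambda^d}.
\end{equation}

\emph{Step 3: enlarging one tile.}
We claim that if $n$ is large, then for all $i$ and all $m\ge n/\zeta$,
\begin{equation}\label{eq:enlarge}
p(m,\theta q_i,8\eta n)\ge(\beta/2)^{C\zeta m^d}\,p(n,q_i,3\eta n)^{(m/n)^d}.
\end{equation}
Let $\psi:\R\to[0,1]$ be smooth and $1$-periodic, equal to $0$ on $[-\zeta/2,\zeta/2]$ and to $1$ on $[\zeta,1-\zeta]$, with $|\psi'|\le4/\zeta$. Set
\[
W^-(x)=\theta q_i\cdot x,\qquad W(x)=\min_{1\le j\le d}\big\{\theta q_i\cdot x+8\eta n\,\psi(x_j/n)\big\}.
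\]
The $j$th function in the minimum has gradient $\theta q_i+te_j$ with $|t|\le32\eta/\zeta$. This vector lies in $\mathcal S'$. Because $d\ge2$, its norm is at least $\theta\min_l|q_i\cdot e_l|>0$. The second derivatives are $O(1/n)$. So $W$ is admissible everywhere when $n$ is large.

Place $\lfloor m/n\rfloor^d$ cubes of the form $nz+\{1,\dots,n\}^d$ inside $\mathcal D=\{1,\dots,m\}^d$. On their boundaries $W=W^-$. Off a set of at most $C\zeta m^d$ sites, $\mathcal D$ is covered by these cubes and $W=W^-+8\eta n$. With probability at least $p(n,q_i,3\eta n)$, a given small cube carries a supersolution within $3\eta n$ of $W^-+4\eta n$. Lemma \ref{lem:glue} now gives \eqref{eq:enlarge}.

From here on we fix a large $\lambda$ for which \eqref{eq:tiles} and \eqref{eq:enlarge} hold and $(r\lambda/n)^d\le1+\eps$.

\emph{Step 4: a background function with no local minima away from $0$.}
Let $\Delta_i'$ be the set of points of $\Delta_i$ at distance at least $\zeta r$ from its boundary. Let $\chi$ be a smooth function with $0\le\chi\le20\eta r$ that vanishes outside the interiors of the $\Delta_i$, equals $20\eta r$ on the $\Delta_i'$, and has $|\nabla\chi|\le C\eta/\zeta\le\beta/2$. Put $U=\theta F^s+\chi$, where $s$ is so small that $F^s\ge F-\eta r$ and the minimizers in \eqref{eq:infconv} move by less than $\rho$. By (F1) and \eqref{eq:infconv}, for each $\xi$ with $\|\xi\|\ge\rho$ there is $q'$ such that
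\begin{equation}\label{eq:super}
U(\xi+u)\le U(\xi)+q'\cdot u+O(|u|^2),\qquad\dist(q',\theta\mathcal S)\le\beta/2.
\end{equation}
For $0<\gamma\le\beta/2$ define
\[
W(\xi)=\inf_\Gamma\ \max_{0\le t\le1}\big\{U(\Gamma(t))+\gamma\cdot\operatorname{length}(\Gamma|_{[t,1]})\big\},
\]
where $\Gamma:[0,1]\to\R^d$ ranges over the polygonal paths from $0$ to $\xi$. Clearly $W\ge U$ and $W(0)=0$. Appending a segment to a path gives
\begin{equation}\label{eq:append}
W(\xi+u)\le\max\Big\{W(\xi),\ \max_{0\le t\le1}U(\xi+tu)\Big\}+\gamma|u|.
\end{equation}
In particular $W$ is $C$-Lipschitz, uniformly in $\gamma$. We claim that
\begin{equation}\label{eq:drain}
\partial^-W(\xi)\subset\{q\in\mathcal S':|q|\ge\gamma\}\qquad\text{for }\|\xi\|\ge\rho.
\end{equation}
Let $q\in\partial^-W(\xi)$. By \eqref{eq:super} and \eqref{eq:append}, $q\cdot u\le(q'\cdot u)^++\gamma|u|$ for all $u$. The right side is the support function of the closed $\gamma$-neighborhood of the segment $[0,q']$. So $q$ lies in this neighborhood, and hence in $\mathcal S'$, because $\mathcal S$ is star-shaped. Next, stopping a nearly optimal path at distance $t<|\xi|$ from $\xi$ shows that $\min_{|u|=t}W(\xi+u)\le W(\xi)-\gamma t$. Letting $t\to0$ gives $|q|\ge\gamma$. This proves \eqref{eq:drain}.

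We now choose $\gamma$ so small that
\begin{equation}\label{eq:low}
W\le\theta F+4\eta r\qquad\text{on }\textstyle\bigcup_i\partial\Delta_i.
\end{equation}
To see that this is possible, let $\xi\in\bigcup_i\partial\Delta_i$, and take a path from (F2) with $t=\eta r$. Replace each of its finitely many excursions into the interior of a cube $\Delta_j$ by a path in $\partial\Delta_j$, along which $F_j$ does not exceed the larger of its two end values. Such a path exists because $d\ge2$: from any boundary point one can descend within a face to a vertex, and then along edges to a fixed vertex minimizing $F_j$. On the new path $\chi=0$ and $F\le F(\xi)+3\eta r$. Hence $\lim_{\gamma\downarrow0}W(\xi)\le\theta F(\xi)+3\eta r$. The uniform Lipschitz bound and compactness give \eqref{eq:low}.

\emph{Step 5: the large trap.}
For large $N$ let $W_N(x)=NW^{s}(x/N)$, now with $s=N^{-1/2}$. Then $|W_N-NW(\cdot/N)|\le C\sqrt N$. By \eqref{eq:infconv} and \eqref{eq:drain}, for $\|x\|\ge2\rho N$ there is $q\in\mathcal S'$ with $|q|\ge\gamma$ and
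\[
W_N(x+e)-W_N(x)\le q\cdot e+N^{-1/2}\qquad\text{for all }e.
\]
So $W_N$ is admissible on $\mathcal D=B(0,LN)\setminus B(0,2\rho N)$ when $N$ is large.

Choose disjoint lattice cubes of side $m=\lfloor rN\rfloor$ inside the sets $N\Delta_i$, and write $\bar F_i=\theta NF_i(\cdot/N)$. By \eqref{eq:low}, $W_N\le\bar F_i+6\eta rN$ on the boundary of the $i$th cube. Since $W\ge U$, we have $W_N\ge\bar F_i+17\eta rN$ on $N\Delta_i'$. With probability $p(m,\theta q_i,8\eta n)$, the $i$th cube carries a supersolution within $8\eta n$ of $\bar F_i+10\eta rN$. Recall that $n$ is fixed while $N\to\infty$.

Apply Lemma \ref{lem:glue} to $W_N$, with $W^-=\theta NF(\cdot/N)-2\eta rN$. Here $|\mathcal Z|\le C\zeta L^dN^d$. By \eqref{eq:tiles}, \eqref{eq:enlarge} and the choice of $\zeta$, with probability at least
\[
(\beta/2)^{C\zeta L^dN^d}\,e^{-(I+\eps)(\lambda m/n)^d}\ \ge\ \exp\big(-[(I+\eps)(1+\eps)+C\eps]N^d\big)
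\]
there is a supersolution $V$ on $\mathcal D$ with $W^-\le V\le W_N$. It satisfies $V\ge(\theta^2-2\eps)N$ outside $B(0,LN)$, and $V\le C\eps N$ on $B(0,2\rho N+1)$. By Lemma \ref{lem:depth}, for \emph{all} large $N$,
\[
P\big(G\ge e^{(1-C\eps)N}\big)\ge\exp\big(-[(I+\eps)(1+\eps)+C\eps]N^d\big).
\]
Letting $N\to\infty$ and then $\eps\to0$ completes the proof.
\end{proof}

\section{Slowdown estimates}\label{sec:slow}
\begin{proof}[Proof of Theorem \ref{thm:slow}]
Let $X^*$ be the radius of piece $0$ in direction $\ell$, and fix a small $\eps>0$.

\emph{Regeneration times.}
If $G\ge u\ge2$, the walk returns to $0$ at least $u$ times with quenched probability at least $1/8$. In that case $\tau_1>u$. So $\prob^0(\tau_1>u)\ge P(G\ge u)/8$.

Conversely, let $r=(\log u)^{d+1}$. If $\tau_1>u$ and $X^*\le r$, then some $x\in B(0,r)$ is visited at least $u/|B(0,r)|$ times. The number of visits to $x$ is dominated by a geometric variable of mean $G_\omega(x,x)$. Hence, for large $u$,
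\[
\prob^0(\tau_1>u)\le Ce^{-cr}+|B(0,r)|\Big(P(G\ge u^{1-\eps})+e^{-u^{\eps/2}}\Big).
\]
The first limit in \eqref{eq:annealed} now follows from Theorem \ref{thm:trap}.

\emph{Annealed slowdown.}
We have
\[
\prob^0(X_n\cdot\ell\le an)\ge\prob^0(\tau_1>n)-\prob^0(X^*>an)\ge\prob^0(\tau_1>n)-Ce^{-cn}.
\]
For the upper bound let $k=\lfloor bn\rfloor$, where
\[
a/\E^0[(X_{\tau_2}-X_{\tau_1})\cdot\ell]<b<1/\E^0[\tau_2-\tau_1].
\]
If $X_n\cdot\ell\le an$, then $X_{\tau_k}\cdot\ell\le an$ or $\tau_k>n$. The first event has exponentially small probability. For the second, truncate the durations of the pieces at $n^{1-\eps}$ and apply Bernstein's inequality. This gives
\[
\prob^0(\tau_k>n)\le Cn\,\prob^0(\tau_1>n^{1-\eps})+e^{-cn^\eps},
\]
and completes the proof of \eqref{eq:annealed}.

\emph{Quenched slowdown.}
We pass from annealed to quenched bounds in the spirit of Gantert and Zeitouni \cite{GZ}. Write $\Lambda(n)=(d\log n/I)^{1/d}$. Fix $a'\in(a,v\cdot\ell)$ and $t>0$ with $(1-t)a'-t>a$.

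Let $m=\lceil e^{(1+\eps)\Lambda(2^k)}\rceil$. By \eqref{eq:annealed},
\[
\prob^0(X_m\cdot\ell\le a'm)=2^{-kd(1+\eps)^d+o(k)}.
\]
By Markov's inequality and the Borel--Cantelli lemma, a.s.\ for large $k$ every $x\in B(0,2^k)$ satisfies $P^x_\omega((X_m-x)\cdot\ell\le a'm)\le t$. Then $E^x_\omega[(X_m-x)\cdot\ell]\ge((1-t)a'-t)m$ for all these $x$. For $2^{k-1}<n\le2^k$, Azuma's inequality over blocks of $m$ steps gives $P^0_\omega(X_n\cdot\ell\le an)\le e^{-cn/m}$. This is the upper bound in \eqref{eq:quenched}.

Now let $\lambda=(1-\eps)\Lambda(n)$. By Theorem \ref{thm:trap}, and by \eqref{eq:killed} with $M=I+1$,
\[
P\big(G_{L\lambda}\ge e^{(1-\eps)\lambda}\big)\ge n^{-d(1-\eps)^d+o(1)}.
\]
This event depends only on the environment in $B(0,L\lambda)$. The box $B(0,n^{1-\eps})$ contains $n^{d(1-\eps)-o(1)}$ disjoint translates of $B(0,L\lambda)$. By Borel--Cantelli, a.s.\ for large $n$ the translated event occurs in one of them. The walk can go directly to the center of this translate and then return to the center $n$ times without leaving the translate. This has probability at least
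\[
\kappa^{dn^{1-\eps}}\big(1-e^{-(1-\eps)\lambda}\big)^n\ge\exp\big(-3ne^{-(1-\eps)\lambda}\big),
\]
and it implies $X_n\cdot\ell\le an$. This is the lower bound in \eqref{eq:quenched}.
\end{proof}

\section{Tail estimates for $dQ/dP$}\label{sec:density}
Start one walk from each site of $H_{-n}$. For $x_1\ge-n$, the expected number of these walks that first reach the level of $x$ at $x$ is
\[
\mu_n(x)=\sum_{z\in H_{-n}}P^z_\omega(X_{T_{x_1}}=x).
\]
This variable depends only on the environment at levels below $x_1$. By translation invariance, $E\mu_n(x)=1$. We put $\mu_n(x)=0$ for $x_1<-n$. The next proposition says that focusing the walks is far more expensive than trapping them.

\begin{proposition}\label{prop:flux}
There are $c,C>0$ such that $P(\mu_n(x)>u)\le Ce^{-u^c}$ for all $n$, $x$ and $u>0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:density} assuming Proposition \ref{prop:flux}]
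\emph{Construction and upper bound.}
For $n\ge0$ let
\[
f_n=\sum_{z\in H_{-n}}G_\omega(z,0)=G\sum_{x\in H_0}\mu_n(x)P^x_\omega(X\text{ visits }0).
\]
By \eqref{eq:back}, Proposition \ref{prop:flux} and H\"older's inequality, for $p\ge2$,
\begin{equation}\label{eq:Lp}
\|f_n/G\|_{L^p(P)}\le\sum_{x\in H_0}Cp^Ce^{-c\|x\|/p}\le Cp^{C'}.
\end{equation}
By \eqref{eq:I}, $G$ has all moments. So $(f_n)$ is bounded in $L^2(P)$. Along a subsequence, the Ces\`aro means of $f_n$, and of $\mu_n(x)$ for every $x$, converge weakly in $L^2(P)$. Call the limits $f$ and $\mu(x)$. Then $E\mu(x)=1$ and $E\mu(x)^2\le C$, and $\mu(x)$ depends only on the levels below $x_1$. The inequalities $f_n\ge\mu_n(x)G_\omega(x,0)$, for $x_1\le0$, pass to the limit:
\begin{equation}\label{eq:flower}
f\ge\mu(x)\,G_\omega(x,0)\qquad(x_1\le0).
\end{equation}
In particular $Ef\ge1$. Decomposing according to the last step gives, for $n\ge1$,
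\[
f_n(\omega)=\sum_e\omega(-e,e)\,f_{n-e\cdot e_1}(\sigma_{-e}\omega).
\]
Hence $f(\omega)=\sum_e\omega(-e,e)f(\sigma_{-e}\omega)$. This says that $dQ=(f/Ef)\,dP$ is invariant. By Kozlov's theorem, $Q$ is the unique invariant probability measure equivalent to $P$.

Since $G\ge1$, the Ces\`aro means of $f_n/G$ converge weakly to $f/G$. So \eqref{eq:Lp} holds for $f/G$, which therefore has a stretched exponential tail. For $\eps\in(0,1)$,
\[
P(f>u)\le P(G\ge u^{1-\eps})+Ce^{-u^{c\eps}}.
\]
With Theorem \ref{thm:trap}, this proves the upper bound.

\emph{Lower bound.}
We may assume $I<\infty$. We must rule out that deep traps are also hard to enter. For $x_1\le0$, let $G^+(x)$ be the expected number of visits to $0$, under $P^x_\omega$, before time $T_{x_1-1}$. It depends only on the levels at or above $x_1$, so it is independent of $\mu(x)$. Also $G^+(x)\le G_\omega(x,0)\le G$. Sorting the visits to $0$ by the lowest level reached before the visit, we get
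\[
G=\sum_{x:\,x_1\le0}P^0_\omega(T_{x_1}<\infty,\ X_{T_{x_1}}=x)\,G^+(x).
\]
Let $r=(\log u)^{d+1}$. By \eqref{eq:back}, outside an event of probability $Ce^{-cr}$ the probabilities in the terms with $\|x\|>r$ add up to at most $1/2$. In that case $G\le2\sum_{\|x\|\le r,\,x_1\le0}G^+(x)$. So for large $u$ there is a deterministic $x$ with
\[
P(G^+(x)>2u)\ge\frac{P(G\ge u^{1+\eps})-Ce^{-cr}}{|B(0,r)|}.
\]
By the Paley--Zygmund inequality, $P(\mu(x)\ge1/2)\ge c$. Independence and \eqref{eq:flower} give $P(f>u)\ge cP(G^+(x)>2u)$. Theorem \ref{thm:trap} now yields the lower bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flux}]
As in \cite{BCR,Pe}, we descend from large scales to small ones. By translation invariance we may take $x=0$. Fix a large integer $N_0$. Put $N_k=2^kN_0$ and $s_k=N_k-N_0$, and let $k^*$ be the largest $k$ with $s_k\le n$. For $k\le k^*$ define
\[
a_k=\max_{z\in\Z^{d-1},\ \|z\|\le N_k}\ \sum_{x\in H_{-s_k}}\mu_n(x)\,\varphi_{N_k}(y(x)-z).
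\]
Fix $k$ and $z$, and write $N=N_k$ and $m=\min(N,n-s_k)$. By the strong Markov property, the sum above equals
\[
\sum_{x\in H_{-s_k-m}}\mu_n(x)\Psi(x),\qquad\Psi(x)=E^x_\omega\,\varphi_N\big(y(X_{T_{-s_k}})-z\big).
\]
Take $\delta\le1$ from Proposition \ref{prop:clt}. Call $x$ \emph{near} if $\|y(x)-z\|\le N^{1/2+\delta/(2d)}$, and \emph{far} otherwise.

By \eqref{eq:lateral} and the Cauchy--Schwarz inequality,
\[
E\big[(\mu_n(x)\Psi(x))^{1/2}\big]\le(E\Psi(x))^{1/2}\le Ce^{-c\|y(x)-z\|/\sqrt N}.
\]
Since the square root is subadditive, w.o.p.\ the far sites contribute at most $1/N$. By Proposition \ref{prop:clt}, w.o.p.\ all near sites satisfy
\[
\Psi(x)\le\varphi_{N+m}(y(x)-z)+CN^{-(d-1)/2-\delta}.
\]
Both statements hold w.o.p.\ for all $z$ at once.

Suppose $k<k^*$. Then $N+m=N_{k+1}$ and $s_k+m=s_{k+1}$. The near sites are covered by at most $CN^{\delta/2}$ lateral cubes of side $\sqrt N$, with integer centers of norm at most $N_{k+1}$. Each cube has $\mu_n$-mass at most $CN^{(d-1)/2}a_{k+1}$. Therefore
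\[
a_k\le\big(1+CN_k^{-\delta/2}\big)a_{k+1}+1/N_k.
\]
If $k=k^*$, then $s_k+m=n$. Since $\mu_n=1$ on $H_{-n}$, the same estimates give $a_{k^*}\le C$.

All these inequalities hold together outside an event of probability $\sum_kCe^{-N_k^c}\le Ce^{-N_0^{c'}}$. They imply $a_0\le C$, and hence
\[
\mu_n(0)\le a_0/\varphi_{N_0}(0)\le CN_0^{(d-1)/2}.
\]
As $N_0$ is arbitrary, the proposition follows.
\end{proof}

\appendix
\section{Appendix}
\subsection{Proof of Proposition \ref{prop:clt}}\label{sec:clt}
Write $\xi_m=y(X_{T_m})$. We first show that for some $\delta_1\in(0,1/6]$,
\begin{equation}\label{eq:drift}
E\big|E^0_\omega\xi_L\big|\le CL^{1/2-\delta_1}\qquad(L\ge1).
\end{equation}
Let $n=\lfloor L/v_1\rfloor$ and $j=\lceil L/\E^0[(X_{\tau_2}-X_{\tau_1})\cdot e_1]\rceil$. The pieces have all moments. So, outside an event of probability $O(L^{-10})$, the numbers of regenerations before times $n$ and $T_L$ are both within $L^{2/3}$ of $j$. By Doob's inequality and the tail of the radii, both $y(X_n)$ and $\xi_L$ are then within $CL^{1/3}$ of $y(X_{\tau_j})$ in $L^1(\prob^0)$. Since $\E^0y(X_{\tau_j})=\E^0y(X_{\tau_1})$ is a constant, \eqref{eq:drift} follows from Theorem \ref{thm:RS}.

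\medskip\noindent\emph{Expansion.}
Let $N$ be large, and put
\[
a=\delta_1/10,\qquad L=\lceil N^{1-a}\rceil,\qquad r=\lceil N^{a/(10d)}\rceil,\qquad k=\lfloor m/L\rfloor\le N^a.
\]
Let $\eta_i=\xi_{(i+1)L}-\xi_{iL}$ and $u_i(z)=\mathbf E\phi(z+Z_{(k-i)L/N})$. Taylor's formula gives $u_i=u_{i+1}+\frac L{2N}\Sigma:\nabla^2u_{i+1}+O((L/N)^{3/2})$, where the colon denotes the inner product of matrices. A telescoping sum therefore yields
\[
\phi(\xi_m/\sqrt N)-\mathbf E\phi(Z_{m/N})=S_1+S_2+S_3,
\]
where
\begin{align*}
S_1&=N^{-1/2}\sum_{i<k}\nabla u_{i+1}(\xi_{iL}/\sqrt N)\cdot\eta_i,\\
S_2&=\frac1{2N}\sum_{i<k}\nabla^2u_{i+1}(\xi_{iL}/\sqrt N):(\eta_i\otimes\eta_i-L\Sigma),\\
|S_3|&\le CN^{-3/2}\sum_{i<k}|\eta_i|^3+CN^{-1/2}|\xi_m-\xi_{kL}|+C\sqrt{L/N}.
\end{align*}
Let $b(x)=E^x_\omega[y(X_{T_{x_1+L}})-y(x)]$. By the quenched Markov property,
\[
|E^0_\omega S_1|\le CE^0_\omega S_1',\qquad S_1'=N^{-1/2}\sum_{i<k}|b(X_{T_{iL}})|.
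\]
Put $S=S_1'+|S_2|+|S_3|$. We will show that $S\le CN^{-a/4}$ w.o.p.\ under $\prob^0$. This suffices. Indeed, $\E^0S^2\le N^C$ by \eqref{eq:lateral} and Jensen's inequality, so $\E^0[S;\,S>CN^{-a/4}]\le Ce^{-N^c}$. Markov's inequality then gives $E^0_\omega S\le2CN^{-a/4}$ w.o.p.

\medskip\noindent\emph{The term $S_3$.}
Let $\mathcal A$ be the event that the pieces $0,\dots,N$ have radius at most $r$, and that every sum of at most $L$ consecutive increments $y(X_{\tau_{j+1}}-X_{\tau_j})$, $1\le j\le N$, has norm at most $r\sqrt L$. By Bernstein's inequality, $\mathcal A$ holds w.o.p. On $\mathcal A$, all the $|\eta_i|$ and $|\xi_m-\xi_{kL}|$ are at most $Cr\sqrt L$. Hence $|S_3|\le Cr^3N^{-a/2}\le CN^{-a/4}$.

\medskip\noindent\emph{The term $S_2$.}
Let $\tau_i'$ be the first of the times $\tau_1,\tau_2,\dots$ at which the level is at least $iL$. Put
\[
\xi_i'=y(X_{\tau_i'}),\qquad\eta_i'=\xi_{i+1}'-\xi_i',\qquad L_i'=(X_{\tau_{i+1}'}-X_{\tau_i'})\cdot e_1.
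\]
On $\mathcal A$ we have $|X_{\tau_i'}-X_{T_{iL}}|\le2r$. So on $\mathcal A$, the term $S_2$ differs by at most $Cr^3/\sqrt L$ from
\[
S_2'=\frac1{2N}\sum_{i<k}\nabla^2u_{i+1}(\xi_i'/\sqrt N):(\eta_i'\otimes\eta_i'-L_i'\Sigma).
\]
Given the pieces up to $\tau_i'$, the number of pieces between $\tau_i'$ and $\tau_{i+1}'$ is a stopping time bounded by $L$. By Wald's identities and the definition of $\Sigma$, the summands of $S_2'$ are martingale differences.

We use Burkholder's inequality in the form $\|\sum_id_i\|_{L^p}\le Cp(\sum_i\|d_i\|_{L^p}^2)^{1/2}$ for $p\ge2$. It gives first $\|\eta_i'\|_{L^{2p}}\le Cp^2\sqrt L$. Since also $\|L_i'\|_{L^p}\le CpL$, a second application gives
\[
\|S_2'\|_{L^p}\le Cp^5L\sqrt k/N\le Cp^5N^{-a/2}.
\]
Markov's inequality with $p=r$ shows that $|S_2'|\le CN^{-a/4}$ w.o.p.

\medskip\noindent\emph{The term $S_1'$.}
Define $\tilde b(x)$ as $b(x)$, but with the expectation restricted to the event $\{T_{x_1+L}<T_{x_1-r}\}$. It depends only on the levels in $(x_1-r,x_1+L)$. By \eqref{eq:back} and \eqref{eq:lateral}, we have $E|b(x)-\tilde b(x)|\le C\sqrt Le^{-cr}$, and w.o.p.
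\begin{equation}\label{eq:b}
|b(x)-\tilde b(x)|\le1\quad\text{and}\quad|b(x)|\le r\sqrt L\qquad\text{for all }x\in B(0,N^2).
\end{equation}
For $1\le i<k$, call $z\in H_{iL-r}$ \emph{exceptional} if $|\tilde b(x)|>L^{1/2-\delta_1/2}$ for some $x\in H_{iL}\cap B(z,4r^2)$. This event depends only on the levels in $(iL-r,(i+1)L)$. By \eqref{eq:drift}, its probability is at most $Cr^{2d}L^{-\delta_1/2}\le N^{-a}$.

Let $J_i$ be the indicator that $X_{T_{iL-r}}$ is exceptional. Condition on the path up to $T_{iL-r}$ and on the environment below level $iL-r$. This determines $J_{i-2},J_{i-4},\dots$, and leaves the law of the remaining environment unchanged. So the sums of the $J_i$ over even $i$ and over odd $i$ are each dominated by a binomial variable of mean at most $1$. Hence $\sum_iJ_i\le r$ w.o.p.

On $\mathcal A$, the site $X_{T_{iL}}$ lies in $B(0,N^2)$ and within distance $4r^2$ of $X_{T_{iL-r}}$. By \eqref{eq:b}, w.o.p.
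\[
S_1'\le N^{-1/2}\Big(k\big(L^{1/2-\delta_1/2}+1\big)+(r+1)\,r\sqrt L\Big)\le CN^{-a/4}.
\]
This completes the proof.\qed

\subsection{Proof of Theorem \ref{thm:T}}\label{sec:T}
Here $(T)$ is not assumed. We quote two results. We call a quantity \emph{negligible} if it decays faster than every power of its parameter.

\begin{theorem}[{\cite[Theorem 1.1 and estimate (5)]{OAI}}]\label{thm:OAI}
Let $d\ge2$, and suppose that $X_n\cdot\ell_0\to\infty$ $\prob^0$-a.s. Then $X_n/n\to v$ a.s., with $v$ deterministic and $v\cdot\ell_0>0$. Moreover, after a signed permutation of the axes, $v_1>0$ and there is $\alpha\in(0,1)$ such that
\[
P\big(P^0_\omega(T_N<T_{-1})<N^{-\alpha}\big)\text{ is negligible in }N.
\]
\end{theorem}

\begin{theorem}[\cite{BDR,GR}]\label{thm:poly}
Let $d\ge2$. If the probability in Definition \ref{def:T} is negligible in $L$, for all $b>0$ and all $\ell$ in a neighborhood of $\ell_0$, then $(T)$ holds in direction $\ell_0$.
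\end{theorem}

Let $S_N=\min(T_N,T_{-N})$. We first show that
\begin{equation}\label{eq:confine}
\prob^0\Big(\max_{n\le S_N}\|X_n\|>CN^2\Big)\le Ce^{-cN}.
\end{equation}
This argument also appears in \cite{OAI}. Fix $u=\pm e_j$ with $j\ge2$, and choose $t>0$ such that $\ell=u+te_1$ has $v\cdot\ell>0$. By Theorem \ref{thm:regen}(1) and the law of large numbers, there are $A,c>0$ such that for large $N$
\[
\prob^0\big(0\le X_n\cdot\ell\le AN\text{ for all }n\le T_{2N}\big)\ge c.
\]
When $X_n\cdot\ell$ first reaches $[2kAN,\infty)$, for $k\ge1$, the half-space ahead of the walk is unexplored. So the translate of this event has conditional probability at least $c$. If the walk has not yet left the slab $\{|x_1|<N\}$, the event makes it leave before $X_n\cdot\ell$ reaches $2(k+1)AN$. Iterating for $k\le N$, and summing over $u$, gives \eqref{eq:confine}.

By Theorem \ref{thm:OAI} and a union bound, outside an event of negligible probability every $x\in B(0,CN^2)$ satisfies
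\[
P^x_\omega(T_{x_1+2N}<T_{x_1-1})\ge(2N)^{-\alpha}.
\]
In such an environment, from any site of this box in the slab, the walk has probability at least $(2N)^{-\alpha}$ of reaching level $N$ before it goes one level down. A descent through $N/2$ given consecutive levels, inside the box and before time $T_N$, thus has probability at most $\exp(-cN^{1-\alpha})$. Together with \eqref{eq:confine}, this shows that
\begin{equation}\label{eq:negl}
\prob^0(T_{-N}<T_N)\quad\text{and}\quad\prob^0(T_N<T_{-1}<T_{2N})\quad\text{are negligible.}
\end{equation}

Let $M$ be the highest level reached before $T_{-1}$. Summing the second bound in \eqref{eq:negl} over dyadic scales shows that $M$, conditioned on $T_{-1}<\infty$, has all moments. The time $\tau_1$ is found by successive attempts \cite{SZ}. Each attempt starts at a new record level, in an unexplored half-space, and it fails if the walk later drops below that level. Consequently $X_{\tau_1}\cdot e_1-1$ is a sum of a geometric number of independent copies of $M+1$, each conditioned on $T_{-1}<\infty$. So $X_{\tau_1}\cdot e_1$ has all moments.

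If $X_{\tau_1}\cdot e_1<N$ and $T_N<T_{-N}$, then $\tau_1\le S_N$. By \eqref{eq:confine} and \eqref{eq:negl}, the radii $R_k$ of the pieces therefore have all moments. By the law of large numbers, $\E^0[X_{\tau_2}-X_{\tau_1}]$ is a positive multiple of $v$. Hence for every $\ell\in S^{d-1}$ with $v\cdot\ell>0$ there is $c>0$ such that, for every $p>1$ and $L\ge1$,
\begin{align*}
\prob^0\Big(\inf_nX_n\cdot\ell\le-L\Big)
&\le\sum_{k\ge0}\Big[\prob^0\big(X_{\tau_k}\cdot\ell\le ck-L/2\big)+\prob^0\big(R_k\ge ck+L/2\big)\Big]\\
&\le C_p\sum_{k\ge0}(k+L)^{-p}.
\end{align*}
The left side is therefore negligible. Since $v\cdot\ell_0>0$, Theorem \ref{thm:poly} gives $(T)$ in direction $\ell_0$.\qed

\end{document}
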